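\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\U}{\mathcal U}\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}\newcommand{\OO}{\mathcal O}
\newcommand{\Sp}{\mathbb S}\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}\newcommand{\R}{\mathsf R}
\begin{document}
\title[Mean dimension of arbitrary products]{Mean dimension of product spaces:\\A formula for arbitrary factors}
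\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B02; 54F45; 55N22.}
\keywords{Mean dimension; Product space; Valuation; Complex cobordism.}

\begin{abstract}
Let $G$ be a countably infinite amenable group. Jin and Qiao proved that $\mdim(X^n,G)=n\cdot\mdim(X,G)$ for every action on a compact metrizable space, while Tsukamoto showed that mean dimension is not additive on products of different systems. We give a formula for every finite or countable product:
$$\mdim\Big(\prod_iX_i,G\Big)=\sup_E\sum_i\mdim_E(X_i,G).$$
Here $E$ ranges over cohomology theories whose coefficient ring is a valuation ring, and $\mdim_E$ is a cohomological version of mean dimension which is additive on products. Fields cannot replace valuation rings: there is a system of mean dimension one whose mean dimension vanishes over every field and every Morava $K$-theory. We also determine all functions of the form $(n_1,\dots,n_k)\mapsto\mdim(X_1^{n_1}\times\dots\times X_k^{n_k},G)$. In particular, the mean dimension of a product of two systems can be any number between the maximum and the sum of their mean dimensions.
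\end{abstract}
\maketitle

\section{Main results}

Mean dimension, introduced by Gromov and developed by Lindenstrauss and Weiss \cite{LW}, counts the parameters of a dynamical system per element of the acting group. This paper expresses the \emph{mean dimension of an arbitrary product} through invariants of the separate factors. The results are stated in this section and the definitions are given in Section 2. Section 3 proves the main theorem, and Section 4 proves the two theorems that complement it.

Throughout, $G$ is a countably infinite discrete amenable group. A \emph{system} is a nonempty compact metrizable space with a continuous action of $G$, and products carry the diagonal action. We omit $G$ from the notation.

Three facts about products form the background. Lindenstrauss and Weiss \cite{LW} proved that $\mdim(X\times Y)\le\mdim(X)+\mdim(Y)$. Tsukamoto \cite{Tsu} showed, using full shifts, that this inequality can be strict. Jin and Qiao \cite{JQ} proved that nothing is lost when all factors coincide:
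\begin{equation}\label{eq:JQ}
\mdim(X^n)=n\cdot\mdim(X).
\end{equation}
These facts leave the general problem open:
\begin{itemize}
\item Which invariants of $X$ and $Y$ determine $\mdim(X\times Y)$, and by what formula?
\end{itemize}

For the covering dimension of finite dimensional compacta, the corresponding problem is solved by Bockstein's theory of cohomological dimension (see \cite{Dr}). In that language, Tsukamoto's theorem says that the mean dimension of the full shift over a finite dimensional alphabet is the largest cohomological dimension of the alphabet over a \emph{field}. One might therefore expect fields, perhaps together with Morava $K$-theories, to govern all products. They do not. The right coefficients turn out to be \emph{valuation rings}.

In Section 2 we attach an invariant $\mdim_W(X)$ to every ring spectrum $W$ with a distinguished central element $t$. Roughly speaking, we linearize over $W$ the problem of refining an open cover, and we give each $j$-dimensional simplex the weight $t^j$. We call $W$ \emph{valued} if $\pi_0W$ is the ring of integers of a non-archimedean valued field in which $t$ has valuation $1$, and $\pi_*W$ is $\pi_0W$ or a Laurent polynomial ring over it. There are two basic examples.
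\begin{itemize}
\item The spectrum $K[[t]]$, where $K$ is ordinary cohomology with coefficients in a field, or a Morava $K$-theory. This gives mean dimension over the field $K$.
\item The spectrum $E_p$ of ordinary cohomology with coefficients in $\Z_{(p)}$, with $t=p$. Here one dimension is traded for one factor of $p$.
\end{itemize}

\begin{theorem}[Main theorem]\label{main}
For every finite or countable family of systems $X_i$,
$$\mdim\Big(\prod_iX_i\Big)=\sup_E\sum_i\mdim_E(X_i),$$
where $E$ ranges over the valued spectra. More precisely:
\begin{enumerate}[(1)]
\item $\mdim_E(\prod_iX_i)=\sum_i\mdim_E(X_i)$ for every valued $E$;
\item $\mdim(X)=\sup_E\mdim_E(X)$ for every system $X$.
\end{enumerate}
\end{theorem}

No finiteness, freeness or minimality is assumed. Formula \eqref{eq:JQ} is the case of equal factors. The next theorem shows that the version of Theorem \ref{main} with fields is false, even for a single factor.

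\begin{theorem}\label{primary}
For every prime $p$ and every real $a\ge0$ there is a system $X=X(p,a)$ such that
$$\mdim(X)=\mdim_{E_p}(X)=a,$$
while $\mdim_W(X)=0$ whenever $p$ is zero or invertible in $\pi_0W$. In particular, $X$ has mean dimension zero over every field and every Morava $K$-theory.
\end{theorem}

Together, the two theorems describe all possible mean dimensions of products.

\begin{theorem}\label{range}
Let $\Phi:\Z_{\ge0}^k\to[0,\infty)$. There exist systems $X_1,\dots,X_k$ with
$$\Phi(n_1,\dots,n_k)=\mdim(X_1^{n_1}\times\dots\times X_k^{n_k})\quad\text{for all }(n_1,\dots,n_k)$$
if and only if $\Phi$ is nondecreasing in each variable, is subadditive, and satisfies $\Phi(l\mathbf n)=l\,\Phi(\mathbf n)$ for all integers $l\ge0$.
\end{theorem}

\begin{remark}
Thus monotonicity, the Lindenstrauss--Weiss inequality and \eqref{eq:JQ} are the only constraints. If $\max(a,b)\le c\le a+b$, the function
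$$\Phi(m,n)=\max\{am+(c-a)n,\ (c-b)m+bn\}$$
gives systems with $\mdim(X)=a$, $\mdim(Y)=b$ and $\mdim(X\times Y)=c$. For instance, all three numbers can equal $1$.
\end{remark}

\begin{remark}
For systems of finite mean dimension, $\mdim(X\times Y)=\mdim(X)+\mdim(Y)$ holds exactly when a single sequence of valued spectra approaches the supremum in (2) for both $X$ and $Y$. This is always so when $Y$ is the shift on $([0,1]^d)^G$ (Remark \ref{cube}). The supremum in (2) need not be attained, as $\prod_pX(p,1-1/p)$ shows.
\end{remark}

The Hahn--Banach theorem and \eqref{eq:JQ} already imply that mean dimension is a supremum of some additive functionals, but they do not say what these are. The content of Theorem \ref{main} is that the explicit cohomological invariants $\mdim_E$ suffice.

Several ideas in the proof come from earlier work. The passage from an orbit segment to a Cartesian power is that of Jin and Qiao \cite{JQ}. The principle that vanishing in complex cobordism gives stable compression of high powers appears in a preprint of OpenAI \cite{OAI}, and was used to compare mean dimension with the radius of comparison (see \cite{EN}). Lemma \ref{descent} contains a form of this principle, which we derive from the nilpotence theorem in the language of thick ideals \cite{Ma}. The key new step, Lemma \ref{key}, is modelled on the valuative criterion for integral dependence. The examples adapt Pontryagin's surfaces and the Edwards--Walsh resolution (see \cite{Dr}).

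\section{A brief review of mean dimension and its coefficients}

\subsection{Mean dimension}
A \textbf{cover} is a finite indexed open cover. Its order is the largest number of members through a point, minus one. We write $\V\succ\U$ if $\V$ refines $\U$, and $\D(\U)$ for the least order of such a $\V$. Product covers are denoted by $\U\times\U'$ and $\U^M$. For a system $X$ and a finite set $F\subset G$, put $\U_F=\bigvee_{g\in F}g^{-1}\U$.

A \textbf{F\o lner sequence} is a sequence of nonempty finite sets $F_n\subset G$ with $|gF_n\triangle F_n|/|F_n|\to0$ for all $g\in G$. Let $\phi$ be a nonnegative, monotone, subadditive function on finite subsets of $G$ with $\phi(Fg)=\phi(F)$. By the Ornstein--Weiss lemma \cite[Appendix]{LW}, $\phi(F_n)/|F_n|$ converges to a limit $\bar\phi$ that does not depend on the F\o lner sequence. The \textbf{mean dimension} is
$$\mdim(X)=\sup_\U\mdim(\U),\qquad\mdim(\U)=\lim_{n\to\infty}\frac{\D(\U_{F_n})}{|F_n|}.$$
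It is standard that this agrees with the definition through $\epsilon$-embeddings used in \cite{JQ}.

\subsection{Tilings}
A \textbf{tiling} is a partition of $G$ into tiles $Sc$, where $c\in G$ and the shape $S$ belongs to a finite family of finite sets containing the identity $e$.

\begin{lemma}[{\cite[Theorem 5.2]{DHZ}}]\label{tilings}
There are tilings $\T_1,\T_2,\dots$ such that every tile of $\T_{j+1}$ is a union of tiles of $\T_j$, and any choice of one shape from each $\T_j$ is a F\o lner sequence.
\end{lemma}

For a fixed tiling, the tiles meeting $F$ lie in $F^+=\bigcup_SSS^{-1}F$, and $|F_n^+|/|F_n|\to1$. Hence, for $\phi$ as above,
\begin{equation}\label{eq:tile}
\bar\phi\le\max_{S\text{ a shape of }\T_j}\frac{\phi(S)}{|S|},\quad\text{and the right side tends to }\bar\phi\text{ as }j\to\infty.
\end{equation}

\subsection{Spectra}
We use \cite{Lu} for foundations. Let $\Sp$ be the sphere spectrum, and let $\Sp[t]=\Sigma^\infty_+\Z_{\ge0}$, an $\mathbb E_\infty$-ring. A \textbf{module} is an $\Sp[t]$-module, and an \textbf{algebra} is an associative ($\mathbb E_1$) $\Sp[t]$-algebra. The symbol $\otimes$ is taken over $\Sp[t]$, and $\wedge$ over $\Sp$. A module is \textbf{finite} if it is built from finitely many cells $\Sigma^j\Sp[t]$. A \textbf{thick ideal} is a class of modules closed under shifts, cofibres, retracts and tensor products with arbitrary modules.

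An algebra $E$ is \textbf{valued} if $\pi_*E$ is the commutative ring $\OO$ or $\OO[u^{\pm1}]$, where $u$ has positive even degree and $\OO=\pi_0E$ is the ring of integers of a field with a real non-archimedean valuation $\nu$ satisfying $\nu(t)=1$.

For a spectrum $A$ with a chosen point $1\in\Omega^\infty A$ and a space $Y$, let $\Omega_1(A;Y)$ be the homotopy fibre of $\Omega^\infty(A\wedge Y_+)\to\Omega^\infty A$ over $1$.

Periodic complex cobordism $MUP=\bigvee_{n\in\Z}\Sigma^{2n}MU$ is an $\mathbb E_\infty$-ring with $\pi_*MUP=\Z[a_1,a_2,\dots][u^{\pm1}]$, where $|a_i|=0$ and $|u|=2$. We need three known results.

\begin{lemma}[\cite{An}; see also \cite{HW}]\label{quot}
Let $P$ be an $\mathbb E_\infty$-ring with homotopy in even degrees, and let $f\in\pi_0P$. Then the cofibre $P/f$ is an associative $P$-algebra whose unit is the quotient map.
\end{lemma}

\begin{lemma}[Nilpotence]\label{nil}
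There is a function $g(n)=o(n)$ with the following property. If $A$ is a ring spectrum with $\pi_jA=0$ for $j<-n$, and $x\in\pi_0A$ maps to zero in $\pi_0(MU\wedge A)$, then $x^{g(n)}=0$.
\end{lemma}
\begin{proof}
We use the Hopkins--Smith form of the nilpotence theorem of \cite{DHS}; see \cite[Section 3]{Ma} and \cite[Appendix B]{BHS}. It says that for each prime $p$ there is a function $f_p(n)=o(n)$ such that, for every connective $p$-local spectrum, every element of $\pi_n$ of Adams--Novikov filtration at least $f_p(n)$ is zero. The fibre of $\Sp_{(p)}\to BP$ is $(2p-3)$-connective, so we may take $f_p(n)\le n/(2p-3)+1$. Thus $g=\max_pf_p$ is $o(n)$. Since $x^s$ has filtration at least $s$, the element $x^{g(n)}\in\pi_n\Sigma^nA$ vanishes at every prime.
\end{proof}

\begin{lemma}[\cite{dJ}; see {\cite[Section 4]{AD}}]\label{alter}
Let $\OO$ be a valuation ring with algebraically closed fraction field. Every finitely generated subring $A\subset\OO$ lies in a regular finitely generated subring of $\OO$.
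\end{lemma}
\begin{proof}
By \cite[Theorems 4.1 and 8.2]{dJ} there is a proper, surjective, generically finite map $Y\to\operatorname{Spec}A$ with $Y$ regular and integral. Embed the function field of $Y$ in that of $\OO$ over $A$. Properness extends this to a map $\operatorname{Spec}\OO\to Y$. Take the coordinate ring of an affine neighbourhood of the image of the closed point.
\end{proof}

\subsection{Mean dimension with coefficients}
For a finite CW complex $Y$ with skeleta $Y^{(k)}$, put
$$\R(Y)=\bigoplus_{k\ge0}\Sigma^\infty_+Y^{(k)},$$
where $t$ acts through the inclusions $Y^{(k)}\subset Y^{(k+1)}$. This is a finite module with one cell for each cell of $Y$. It is functorial for cellular maps, and
$$\R(Y\times Y')\simeq\R(Y)\otimes\R(Y'),\qquad\R(Y)[1/t]\simeq Y_+\wedge\Sp[t^{\pm1}].$$

Let $\U=(U_i)_{i\in I}$ be a cover of a nonempty compact metrizable space, and let $\V\succ\U$. Let $\Pi(\V)$ be the finite poset of nonempty intersections of members of $\V$, ordered by reverse inclusion. For $V\in\Pi(\V)$, let $\Delta(V)$ be the face of the simplex $\Delta^I$ spanned by $\{i:V\subset U_i\}$. Define the finite module
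$$B=B(\U,\V)=\holim_{V\in\Pi(\V)}\R(\Delta(V)).$$
This is a finite limit, so it commutes with sums and tensor products. Each $\Delta(V)$ is contractible, so $B[1/t]=\holim\Sp[t^{\pm1}]$. Let $\one\in\pi_0B[1/t]$ be the constant section.

Let $W$ be an algebra. An element of $\pi_0(W\otimes B[1/t])$ \textbf{lifts} if it comes from $\pi_0(W\otimes B)$. We define
$$\D_W(\U)=\min\{k\in\Z_{\ge0}:\ t^k\one\text{ lifts over $W$ for some }\V\succ\U\}.$$

\begin{lemma}\label{basic}
Let $W$ be an algebra.
\begin{enumerate}[(a)]
\item If $\U'\succ\U$, then $\D_W(\U)\le\D_W(\U')$. If $\varphi$ is continuous, then $\D_W(\varphi^{-1}\U)\le\D_W(\U)$. A lift for $\V$ gives a lift for each refinement of $\V$.
\item $\D_W(\U)\le\D(\U)$.
\item There are maps in both directions between $B(\U\times\U',\V\times\V')$ and $B(\U,\V)\otimes B(\U',\V')$ that match $\one$ with $\one\otimes\one$. In particular, $\D_W(\U\times\U')\le\D_W(\U)+\D_W(\U')$.
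\item If the space is partitioned into finitely many clopen sets, then $\D_W(\U)$ is the maximum of its values on these sets.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A refinement map of index sets induces $B(\U',\V)\to B(\U,\V)$. Now let $\V'\succ\varphi^{-1}\V$. For $V'\in\Pi(\V')$, let $\theta(V')$ be the intersection of the members of $\V$ containing $\varphi(V')$. Then $\theta$ preserves order and $\Delta(\theta V')\subset\Delta(V')$, so we obtain $B(\U,\V)\to B(\varphi^{-1}\U,\V')$. All these maps preserve $\one$.

(b) By (a) we may assume that $\U$ has order $k=\D(\U)$. Then every $\Delta(V)$ equals its $k$-skeleton, so the $k$th summand of $B$ is $\holim\Sp$ and contains a lift of $t^k\one$.

(c) We have $\Pi(\V\times\V')=\Pi(\V)\times\Pi(\V')$. There are cellular maps $\Delta^I\times\Delta^{I'}\rightleftarrows\Delta^{I\times I'}$ which carry $\Delta^J\times\Delta^{J'}$ and $\Delta^{J\times J'}$ into each other for all nonempty $J\subset I$ and $J'\subset I'$. They are built cell by cell, since the $k$-skeleton of a contractible complex is $(k-1)$-connected. They induce the required maps. Lifts can then be multiplied in $W$.

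(d) If $\V$ refines the partition, then $B$ splits accordingly.
\end{proof}

By (a) and (c), the Ornstein--Weiss lemma applies to $F\mapsto\D_W(\U_F)$. We define the \textbf{mean dimension with coefficients in $W$} by
$$\mdim_W(X)=\sup_\U\mdim_W(\U),\qquad\mdim_W(\U)=\lim_{n\to\infty}\frac{\D_W(\U_{F_n})}{|F_n|}.$$
It is a conjugacy invariant, and $\mdim_W(\U)\le\mdim(\U)$ by (b).

\section{Proof of the main theorem}

We begin with a K\"unneth formula. For a valued spectrum $E$, put
$$\delta_E(\U)=\inf\{\nu(x):\ x\in\OO,\ x\one\text{ lifts over $E$ for some }\V\succ\U\}.$$
Clearly $\delta_E\le\D_E\le\delta_E+1$. If $\nu$ takes integer values, then $\delta_E=\D_E$.

\begin{lemma}\label{kunneth}
If $E$ is valued, then $\delta_E(\U\times\U')=\delta_E(\U)+\delta_E(\U')$.
\end{lemma}
\begin{proof}
Let $B=B(\U,\V)$, and regard $E\otimes B$ as a right $E$-module. A valuation ring is coherent, and its finitely presented modules are sums of cyclic ones. So $\pi_*(E\otimes B)$ is a finite sum of cyclic modules. Realizing each summand by a map from a shift of $E$ or of a cofibre $E/x$ with $x\ne0$, we get $E\otimes B\simeq L\oplus T$, where $L$ is finite free and $T[1/t]=0$. The elements that lift are therefore those of the lattice $\pi_*L\subset\pi_*(E\otimes B[1/t])$.

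Evaluation at one element of $\Pi(\V)$ sends $\one$ to $1$ and sends the lattice into $\pi_*E$. Hence the lattice has a basis containing an element $v=\one\alpha$ with $0\ne\alpha\in\OO$. Since $\one$ comes from $B[1/t]$, we have $x\one=\one x$. So $x\one$ lifts if and only if $\alpha\mid x$.

Treat $B'=B(\U',\V')$ in the same way as a left module, obtaining $L'$ and $v'=\alpha'\one$. From $E\otimes B\otimes B'\simeq(E\otimes B)\otimes_E(E\otimes B')$ we see that the lattice of $B\otimes B'$ is $\pi_*L\otimes_{\pi_*E}\pi_*L'$. Moreover,
$$x(\one\otimes\one)=v\,\frac{x}{\alpha\alpha'}\otimes v'.$$
This element lifts if and only if $\alpha\alpha'\mid x$. Every cover of a product of two compact spaces is refined by a product cover, so Lemma \ref{basic}(a),(c) finishes the proof.
\end{proof}

The next two lemmas lead from lifts back to actual refinements.

\begin{lemma}\label{unstable}
If $\D_{\Sp[t]}(\U)\le k$, then there is $N$ such that $\D(\U^M)\le kM+N$ for all $M$.
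\end{lemma}
\begin{proof}
We first prove the following claim. \emph{If $t^r\one$ lifts to $B(\U,\V)$, where $r\ge2$, and the order complex $|\Pi(\V)|$ has dimension at most $2r-1$, then $\D(\U)\le r$.}

The component of the lift in the $r$th summand of $B$ gives a point of $\holim_V\Omega_1(\Sp;\Delta(V)^{(r)})$. The space $\Delta(V)^{(r)}$ is $(r-1)$-connected. By Freudenthal's theorem, its natural map to $\Omega_1(\Sp;\Delta(V)^{(r)})$ is $(2r-1)$-connected. By obstruction theory, $\holim_V\Delta(V)^{(r)}$ is nonempty. In other words, there is a map $\psi:|\Pi(\V)|\to(\Delta^I)^{(r)}$ that sends each simplex $V_0\supset\dots\supset V_j$ into $\Delta(V_j)$.

A partition of unity subordinate to $\V$, followed by barycentric subdivision of the nerve, gives a map $h$ from the space to $|\Pi(\V)|$ such that $h(x)$ lies in a simplex all of whose vertices contain $x$. The coordinates of $\psi h$ are positive only on the corresponding sets $U_i$, and at most $r+1$ of them are positive at each point. This proves the claim.

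Now choose $\V$ for which $t^k\one$ lifts, and put $N=\dim|\Pi(\V)|+2$. Let $\U'$ be a cover of another space, of order at most $q$, where $q\ge N$. Then $\dim|\Pi(\U')|\le q$, and $t^q\one$ lifts to $B(\U',\U')$. By Lemma \ref{basic}(c), the claim applies to $(\U\times\U',\V\times\U')$ with $r=k+q$. Thus $\D(\U\times\U')\le k+q$. The lemma follows by induction on $M$, taking $q=k(M-1)+N$ and a suitable refinement $\U'$ of $\U^{M-1}$.
\end{proof}

Write $MUP[t]=MUP\wedge\Sp[t]$.

\begin{lemma}\label{descent}
Suppose that $MUP[t]$ lies in the thick ideal generated by $\Sp[t]/t$ and algebras $W_1,\dots,W_s$. If $\D_{W_i}(\U)\le k$ for all $i$, then $\D(\U^M)\le kM+o(M)$.
\end{lemma}
\begin{proof}
Choose one $\V$ that works for all $i$, and put $B=B(\U,\V)$. The cofibre of $B\to B[1/t]$ is the colimit of the modules $B/t^l$. The image of $t^k\one$ in it vanishes after tensoring with each $W_i$. So, for some $l$, this image comes from a map $\xi:\Sp[t]\to C=B/t^l$ that vanishes in every $\pi_0(W_i\otimes C)$.

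Let $\beta:A\to\Sp[t]$ be the fibre of $\xi$. By construction, the composite $A\xrightarrow{\beta}\Sp[t]\xrightarrow{t^k\one}B[1/t]$ factors through $B$. Let $C_M$ be the cofibre of $\beta^{\otimes M}:A^{\otimes M}\to\Sp[t]$.

Since $W_i$ is an algebra, $W_i\otimes\xi$ is null, so $W_i\otimes\beta$ has a section. Applying $\beta$ to one factor at a time, we get
$$W_i\otimes C_M\simeq\bigoplus_{j=0}^{M-1}W_i\otimes C\otimes A^{\otimes j}.$$
The map $t^{2l}$ is null on $C$, and hence on $W_i\otimes C_M$ for every $M$.

Consider the modules $W$ for which a single power of $t$ is null on $W\otimes C_M$ for all $M$. They form a thick ideal, because exponents add in cofibre sequences. This ideal contains $\Sp[t]/t$ and all the $W_i$, so it contains $MUP[t]$. As $MU$ is a summand of $MUP$ and $C_M$ is finite, there is an exponent $d$, independent of $M$, such that $t^d\in\pi_0\End(C_M)$ maps to zero in $\pi_0(MU\wedge\End(C_M))$. Here $\End$ is the ring spectrum of module endomorphisms.

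The cells of $C_M$ lie in dimensions between $-bM$ and $bM$, for a constant $b$. So $\End(C_M)$ has no homotopy below degree $-2bM$. By Lemma \ref{nil}, $t^{d_M}$ is null on $C_M$, where $d_M=d\cdot g(2bM)=o(M)$. Hence $t^{d_M}$ lifts along $\beta^{\otimes M}$, and so $t^{kM+d_M}\one^{\otimes M}$ lifts to $B^{\otimes M}$. By Lemma \ref{basic}(c),
$$\D_{\Sp[t]}(\U^M)\le kM+d_M.$$
Apply Lemma \ref{unstable} to $\U^{M_0}$ and use the subadditivity of $\D$. This gives $\lim_M\D(\U^M)/M\le k+d_{M_0}/M_0$. Now let $M_0\to\infty$.
\end{proof}

\begin{lemma}[Key lemma]\label{key}
For every cover $\U$ of a system there is a valued spectrum $E$ with $\mdim_E(\U)=\mdim(\U)$.
\end{lemma}
\begin{proof}
Put $a=\mdim(\U)$. We may assume that $a>0$. Let $\I$ be the thick ideal generated by $\Sp[t]/t$ and all algebras $W$ with $\mdim_W(\U)<a$.

\medskip\noindent\emph{Step 1: $MUP[t]\notin\I$.}
Otherwise finitely many such algebras $W_i$ suffice to generate $MUP[t]$. Choose $a'<a$ larger than every $\mdim_{W_i}(\U)$. By \eqref{eq:tile}, there is a tiling all of whose shapes $S$ satisfy $\D_{W_i}(\U_S)\le a'|S|$ for all $i$. Lemma \ref{descent} gives
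$$\D((\U_S)^M)\le a'|S|M+o(M).$$
Let $Sc_1,\dots,Sc_M$ be the tiles of shape $S$ that meet $F_n$. The join of the covers $\U_{Sc_j}$ is the pullback of $(\U_S)^M$ under $x\mapsto(c_1x,\dots,c_Mx)$. Sum over the finitely many shapes. Since $|F_n|\to\infty$, we obtain $\D(\U_{F_n})\le a'|F_n^+|+o(|F_n|)$. Hence $a\le a'$, a contradiction.

\medskip\noindent\emph{Step 2: negligible ideals.}
Let $P$ be obtained from $MUP[t]$ by adjoining at most countably many polynomial variables of degree $0$, that is, by smashing with $\Sigma^\infty_+$ of a free commutative monoid. It is an $\mathbb E_\infty$-ring with $\pi_*P=P_0[u^{\pm1}]$, where $P_0$ is a polynomial ring over $\Z$ in countably many variables.

For a finite sequence $\mathbf f$ in $P_0$, let $P/\mathbf f$ be the tensor product over $P$ of the algebras $P/f_i$ from Lemma \ref{quot}. Every element of the ideal $(\mathbf f)$ acts as zero on it. So, if the terms of $\mathbf g$ lie in $(\mathbf f)$, then $P/(\mathbf f,\mathbf g)$ is a finite sum of shifts of $P/\mathbf f$. It follows that the condition $P/\mathbf f\in\I$ depends only on the ideal $\mathfrak b=(\mathbf f)$. When it holds, we call $\mathfrak b$ \emph{negligible}. The following properties hold.
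\begin{enumerate}[(N1)]
\item A finitely generated ideal containing a negligible ideal is negligible. Adjoining variables to $P$ does not affect negligibility.
\item If $\mathfrak b+(g)$ and $\mathfrak b+(h)$ are negligible, then so is $\mathfrak b+(gh)$.
\item If $q\in P_0[x]$ is monic of positive degree and $\mathfrak b+(q)$ is negligible in $P[x]$, then $\mathfrak b$ is negligible.
\item If $\mathfrak b+(gx-h)$ and $\mathfrak b+(hx-g)$ are negligible in $P[x]$, then $\mathfrak b$ is negligible.
\end{enumerate}
Property (N1) is immediate. Property (N2) follows from the cofibre sequence $P/g\to P/gh\to P/h$. Property (N3) holds because $P[x]/q$ is a nonzero free $P$-module.

For (N4), put $y=x^{-1}$ and consider the square of free $P$-modules
$$\begin{array}{ccc}
P[x]\oplus yP[y]&\longrightarrow&P[x^{\pm1}]\\
\downarrow&&\downarrow\\
P[x]\oplus P[y]&\longrightarrow&P[x^{\pm1}].
\end{array}$$
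The horizontal maps are differences of inclusions, and the vertical maps are multiplication by $gx-h$. The top map is an equivalence and the bottom map has fibre $P$. Taking vertical cofibres gives a fibre sequence
$$P\to P[x]/(gx-h)\oplus P[y]/(g-hy)\to P[x^{\pm1}]/(gx-h).$$
Tensor it over $P$ with $P/\mathbf f$. The middle term then lies in $\I$ by hypothesis. The last term is a mapping telescope of the first summand of the middle term, so it lies in $\I$ too. This proves (N4).

\medskip\noindent\emph{Step 3: a valuation ring.}
Call an ideal \emph{essential} if it contains no negligible ideal. By Step 1, the zero ideal of $\pi_0MUP[t]$ is essential. Increasing unions of essential ideals are essential, also when variables are added along the way.

By (N3), we can adjoin to an essential ideal any monic polynomial of positive degree in a new variable and keep it essential. By (N4), for any $g,h\in P_0$ we can likewise adjoin one of $gx-h$ and $hx-g$. Carry out all these countably many tasks for the current ring, repeat with the resulting ring, and take the union. We obtain a ring $P$ as in Step 2 and an essential ideal modulo which every task with coefficients in $P_0$ has been solved.

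Enlarge this ideal to a maximal essential ideal $\mathfrak p$. It is proper because $(1)$ is negligible, and it is prime by (N2). Put $\OO'=P_0/\mathfrak p$. Of any two elements of $\OO'$ one divides the other, and every monic polynomial of positive degree has a root. So $\OO'$ is a valuation ring with algebraically closed fraction field. Moreover, every element of $\OO'$ is the image of a variable.

The ideal $(t)$ is negligible, so $t\ne0$ in $\OO'$. Every ideal $(ty-1)$ is negligible, because $\D_W=0$ when $t$ is invertible in $W$. So $t$ is not a unit of $\OO'$. Let $\mathfrak q\subset P_0$ be the preimage of the prime ideal $\sqrt{t\OO'}$.

\medskip\noindent\emph{Step 4: a valued spectrum.}
By Lemma \ref{alter}, we can exhaust $P_0$ by polynomial subrings $Q_1\subset Q_2\subset\cdots$, each generated by finitely many of the variables, whose images in $\OO'$ are regular. Localize $Q_n$ at $\mathfrak q\cap Q_n$ to get $Q_n'$, and let $\mathfrak p_n\subset Q_n'$ be the ideal generated by $\mathfrak p\cap Q_n$.

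The ring $Q'_{n+1}/\mathfrak p_nQ'_{n+1}$ is a localization of a polynomial ring over the regular ring $Q_n'/\mathfrak p_n$, so it is regular. It surjects onto the regular local ring $Q'_{n+1}/\mathfrak p_{n+1}$. The kernel of a surjection of regular local rings is generated by a regular sequence, and this applies also to $Q_1'\to Q_1'/\mathfrak p_1$. The maps $Q_n'\to(P_0)_{\mathfrak q}$ are flat. Concatenating the sequences and clearing denominators, we get elements $f_1,f_2,\dots\in\mathfrak p$ that form a regular sequence in $(P_0)_{\mathfrak q}$ and generate $\mathfrak p(P_0)_{\mathfrak q}$.

Thus
$$E'=\operatorname*{colim}_n\,(P/(f_1,\dots,f_n))_{\mathfrak q}$$
is an algebra with $\pi_*E'=\OO'_{\mathfrak q}[u^{\pm1}]$. Let $E$ be its $t$-adic completion. Then $E$ is an algebra with $\pi_*E=\OO[u^{\pm1}]$, where $\OO=\varprojlim\OO'_{\mathfrak q}/t^n$. The maximal ideal of $\OO'_{\mathfrak q}$ is the radical of $t$. Hence $\OO'_{\mathfrak q}/\bigcap_n(t^n)$ is a valuation ring of rank one, and $\OO$ is its completion. So $E$ is valued.

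\medskip\noindent\emph{Step 5: $\mdim_E(\U)=a$.}
Suppose that $\mdim_E(\U)<a$. By \eqref{eq:tile}, there is a tiling all of whose shapes satisfy $k_S+1<a|S|$, where $k_S=\D_E(\U_S)$. For each shape, choose $B_S=B(\U_S,\V_S)$ for which $t^{k_S}\one$ lifts over $E$. Let $D_S$ be the cofibre of $B_S\to B_S[1/t]$, and let $\xi_S\in\pi_0D_S$ be the image of $t^{k_S}\one$. Then $\xi_S$ vanishes in $E\otimes D_S$.

The module $D_S$ is a colimit of the modules $B_S/t^l$, so $E'\otimes D_S\simeq E\otimes D_S$. Therefore there are $n$ and $s\in P_0\setminus\mathfrak q$ such that $s\xi_S=0$ in $\pi_0(P/(f_1,\dots,f_n)\otimes D_S)$ for all the finitely many shapes. Since $s\notin\mathfrak q$, the element $s$ divides $t$ in $\OO'$. Write $t-sy\in\mathfrak p$ with $y\in P_0$, and put
$$W=P/(f_1,\dots,f_n,t-sy).$$
Then $t\xi_S=ys\xi_S=0$ in $\pi_0(W\otimes D_S)$, so $\D_W(\U_S)\le k_S+1<a|S|$. By \eqref{eq:tile}, $\mdim_W(\U)<a$. Thus $W\in\I$, which contradicts the fact that $\mathfrak p$ is essential.
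\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Every cover of $\prod_iX_i$ is refined by a product $\prod_i\U_i$ in which all but finitely many $\U_i$ have a single member. We have $(\prod_i\U_i)_F=\prod_i(\U_i)_F$. Since $\delta_E$ and $\D_E$ differ by at most $1$ and $|F_n|\to\infty$, Lemma \ref{kunneth} gives (1). Lemmas \ref{basic}(b) and \ref{key} give (2). The product formula is (2) applied to $\prod_iX_i$, combined with (1).
\end{proof}

\begin{remark}\label{cube}
Let $\U=\{[0,1),(0,1]\}$, and let $\V$ be the cover by open vertex stars of a subdivision of $[0,1]$. Then $B(\U,\V)$ is the fibre of $\R(\partial\Delta^1)\to\R(\Delta^1)$. It is free of rank one, and its generator maps to $t\one$. Hence $\delta_E(\U)=1$ for every valued $E$. By Lemma \ref{kunneth}, the shift on $([0,1]^d)^G$, which has mean dimension $d$, has $\mdim_E=d$ for every valued $E$. Consequently
$$\mdim(X\times([0,1]^d)^G)=\mdim(X)+d$$
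for every system $X$.
\end{remark}

\section{Proofs of Theorems \ref{primary} and \ref{range}}

Fix a prime $p$. Recall that $E_p=H\Z_{(p)}$ with $t=p$. It is valued with an integer-valued valuation, so $\D_{E_p}$ is additive on product covers by Lemma \ref{kunneth}.

Let $K$ be a finite simplicial complex, and let $\mathcal S_K$ be its cover by open vertex stars. Then $\Pi(\mathcal S_K)$ is the poset of simplices of $K$. A cover $\U=(U_i)_{i\in I}$ of $K$ is \textbf{combinatorial} if its members are complements of subcomplexes. In that case $\mathcal S_K\succ\U$, and we write $\Delta(\sigma)$ for $\Delta(\st\sigma)$.

Let $Q$ be the chain complex with $Q_j=C_j(\Delta^I;\Z/p^j)$. A chain map or homotopy from $C_*(K)$ to $C_*(\Delta^I)$ or to $Q$ is \textbf{carried} if it sends each simplex $\sigma$ to a chain supported on $\Delta(\sigma)$. Choose a carried augmentation-preserving chain map $\varphi:C_*(K)\to C_*(\Delta^I)$. It is unique up to carried homotopy. Let $\bar\varphi$ be the induced map to $Q$.

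\begin{lemma}\label{chains}
For a combinatorial cover $\U$, we have $\D_{E_p}(\U)\le k$ if and only if $p^k\bar\varphi$ has a carried null-homotopy. Moreover, $\D_{E_p}(\mathcal S_K)=\dim K$.
\end{lemma}
\begin{proof}
The complex $E_p\otimes\R(Y)$ is the subcomplex $\bigoplus_jp^jC_j(Y;\Z_{(p)})$ of the cellular chains of $Y$. The diagram of chain complexes of the closed simplices of $K$ is a projective resolution of the constant diagram. So a homotopy limit over the simplices is computed by the complex of carried maps out of $C_*(K)$. The class $\one$ is represented by $\varphi$, and it lies in $H^0(K;\Z_{(p)})\subset H^0(K;\mathbb Q)$. The long exact sequence for the quotient $Q$ now proves the criterion for $\V=\mathcal S_K$.

Any other $\V$ is refined by the star cover of a subdivision of $K$. Composing with the subdivision operator turns a null-homotopy for the subdivision into one for $K$. This proves the first assertion.

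For $\U=\mathcal S_K$ we have $\Delta(\sigma)=\sigma$. So $\varphi$ is the inclusion and every carried homotopy is zero. Thus the criterion reads $k\ge\dim K$.
\end{proof}

The next lemma lowers the dimension over all fields at a small cost over $E_p$. The point is that this cost depends only on a bound for the ratio $n/m$.

\begin{lemma}\label{modify}
Let $\dim K=n\le rm$, where $m\ge2$ and $r\ge1$ are integers. There are an $n$-dimensional finite simplicial complex $K'$ and a piecewise linear surjection $\pi:K'\to K$, under which preimages of subcomplexes are subcomplexes, with the following properties.
\begin{enumerate}[(a)]
\item $\D_W(\pi^{-1}\mathcal S_K)\le m$ whenever $p$ is zero or invertible in $\pi_0W$.
\item Every combinatorial cover $\U$ of $K$ satisfies $\D_{E_p}(\pi^{-1}\U)\ge\D_{E_p}(\U)-2r^2$. If $\U$ has at most $m$ members, then $\D_{E_p}(\pi^{-1}\U)=\D_{E_p}(\U)$.
\end{enumerate}
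\end{lemma}
\begin{proof}
Put $c=2r^2$ and $q=p^2$. Fix $N$ larger than $c$ and than the number of subcomplexes of $K$. For a closed simplex $\sigma$ of $K$, set
$$\Theta_\sigma=\Omega_1(\Sp/p;\sigma^{(m)}),\qquad\Theta'_\sigma=\Omega_1(\Sp[1/p];\sigma^{(m)}).$$
Both spaces are $(m-1)$-connected, and they are contractible if $\dim\sigma\le m$. The homotopy groups of $\Theta'_\sigma$ are $\Z[1/p]$-modules, so $\Theta'_\sigma$ is acyclic modulo $p^N$. The space $\Theta_\sigma$ is naturally a torsor under the infinite loop space $\Gamma_\sigma$ of the fibre of $\Sp/p\wedge\sigma^{(m)}_+\to\Sp/p$. Multiplication by $q$ on $\Gamma_\sigma$ is naturally null, because it is null on $\Sp/p$.

\medskip\noindent\emph{A transfer of degree $p^c$.}
We work in the derived category of diagrams of chain complexes indexed by the simplices of $K$. The functor $h=H_0\holim$ vanishes on diagrams whose homology lies in degrees greater than $n$.

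Write $H=C_*(\Gamma)=\Z\oplus J$, where $J$ has homology in degrees at least $m$. Let $\varepsilon$ and $\iota$ be the projections of $H$ onto $\Z$ and $J$. The endomorphisms of the Hopf algebra $H$ form a ring under convolution $*$, with unit $\varepsilon$. The power $(\varepsilon+\iota)^{*q}$ is induced by multiplication by $q$ on $\Gamma$, so it equals $\varepsilon$. Expanding gives $q\iota=\iota^{*2}*y$, where $y$ is a polynomial in $\iota$. By induction,
$$q^r\iota=\iota^{*(r+1)}*y^{*r}.$$
This map factors through $J^{\otimes(r+1)}\otimes H$, which lies in degrees greater than $n$. So $q^r$ kills $h(J\otimes A)$ for every diagram $A$ in nonnegative degrees.

The homotopy quotient of $\Theta_\sigma$ by $\Gamma_\sigma$ is a point. The bar construction therefore filters the cofibre of $C_*(\Theta)\to\Z$ with quotients $\Sigma^lC_*(\Theta)\otimes J^{\otimes l}$, for $l\ge1$. Those with $l>r$ lie in degrees greater than $n$. Hence $q^{r^2}=p^c$ kills $h$ of this cofibre. Thus $p^c\in h(\Z)$ lifts to $h(C_*(\Theta))$, and modulo $p^N$ it lifts to $h(C_*(\Theta\times\Theta';\Z/p^N))$.

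Let $Y$ be the homotopy colimit of $\Theta\times\Theta'$, and let $Y_\sigma\subset Y$ be the part indexed by the faces of $\sigma$. There are natural equivalences $Y_\sigma\to\Theta_\sigma\times\Theta_\sigma'$, and $Y_\sigma\cap Y_\tau=Y_{\sigma\cap\tau}$. The lift is represented by a map into singular chains,
$$\lambda:C_*(K;\Z/p^N)\to C_*(Y;\Z/p^N),$$
which sends each $\sigma$ into $Y_\sigma$ and multiplies the augmentation by $p^c$. Since $Y_\sigma$ is contractible for $\dim\sigma\le m$, there is also an augmentation-preserving chain map $\mu:C_*(K^{(m)})\to C_*(Y)$ that sends each $\sigma$ into $Y_\sigma$.

\medskip\noindent\emph{The complex $K'$.}
The singular simplices occurring in $\lambda$ and $\mu$, with their faces, form a finite $\Delta$-complex of dimension at most $n$ that maps to $Y$. Let $K'$ be its second barycentric subdivision. We regard $\lambda$ and $\mu$ as maps to the chains of $K'$.

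Each simplex $\kappa$ of $K'$ lies in the interior of one cell of the $\Delta$-complex, up to its boundary. Let $\gamma(\kappa)$ be the least $\sigma$ such that this cell maps into $Y_\sigma$. The map $\gamma$ preserves order. Let $\pi:K'\to K$ be the induced map of barycentric subdivisions. It sends the interior of $\kappa$ into the interior of $\gamma(\kappa)$. So $\pi^{-1}(\sigma)$ is a subcomplex, and it supports $\lambda(\sigma)$.

By the acyclic carrier theorem, $\pi_*\lambda$ induces multiplication by $p^c\ne0$ on $H_*(\sigma,\partial\sigma;\Z/p^N)$ for every $\sigma$. Hence $\pi$ is onto, and $\dim K'=n$.

\medskip\noindent\emph{Proof of (a).}
For the cover $\pi^{-1}\mathcal S_K$ we have $\Delta(\kappa)=\gamma(\kappa)$. The maps $\kappa\to Y_{\gamma(\kappa)}$ give points of $\holim_\kappa\Theta_{\gamma(\kappa)}$ and of $\holim_\kappa\Theta'_{\gamma(\kappa)}$. The unit of $W$ factors through $\Sp/p$ or through $\Sp[1/p]$. So one of these points yields a lift of $t^m\one$ over $W$.

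\medskip\noindent\emph{Proof of (b).}
Deleting repeated members of $\U$ changes neither side, so we may assume that $p^NQ=0$. Let $\varphi'$ be a carried augmentation-preserving chain map for $\pi^{-1}\U$. Modulo $p^N$, the maps $\varphi'\lambda$ and $p^c\varphi$ are carried homotopic. A carried null-homotopy of $p^k\bar\varphi'$, composed with $\lambda$, therefore gives one of $p^{k+c}\bar\varphi$. Lemma \ref{chains} yields the inequality.

If $\U$ has at most $m$ members, then $Q_j=0$ for $j\ge m$. Using $\mu$ in place of $\lambda$ gives a carried null-homotopy of $p^k\bar\varphi$ on $K^{(m)}$, and it extends by zero to $K$. The opposite inequality is Lemma \ref{basic}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{primary}]
For $a=0$ take a point. Let $a>0$.

\medskip\noindent\emph{Construction.}
We choose inductively a subsequence of the tilings of Lemma \ref{tilings}, again denoted by $\T_1,\T_2,\dots$. Let $\T_0$ be the tiling by singletons, which has a single type of tile. The \emph{type} $\tau$ of a tile $Sc\in\T_i$ consists of its shape $S_\tau=S$ and the list of pairs $(\tau',c'c^{-1})$ for the tiles $S_{\tau'}c'\in\T_{i-1}$ inside it. There are finitely many types at each level $i$.

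To each type of level $i\ge1$ we attach a complex $K_\tau$ of dimension $n_\tau=\lfloor a|S_\tau|\rfloor$. At level $0$ the complex is a point, and we put $n_\tau=0$. Put
$$\A_i=\bigsqcup_{\tau\text{ of level }i}S_\tau\times K_\tau,$$
and fix a metric on it. We also define combinatorial covers $\W_{j,\tau}$ of $K_\tau$ for $1\le j\le i$.

Suppose that the levels below $i$ have been constructed. Put $r_i=\lceil ai\rceil$ and $m_\tau=\lceil|S_\tau|/i\rceil$. Choose $\T_i$ so far along the sequence that all its types satisfy the following conditions:
\begin{enumerate}[(i)]
\item $|S_\tau|\ge2^{i+1}r_i^2$;
\item $m_\tau$ is at least the number of members of every cover $\W_{j,\tau'}$ defined so far.
\end{enumerate}
Let
$$\hat K_\tau=\prod_{(\tau',d)}K_{\tau'}\times[0,1]^{\,n_\tau-\sum n_{\tau'}},$$
where the product and the sum run over the list of $\tau$. Define $S_\tau\times\hat K_\tau\to\A_{i-1}$ by $(s'd,z)\mapsto(s',z_{(\tau',d)})$ for $s'\in S_{\tau'}$. Triangulate $\hat K_\tau$, subdividing the product cells, so finely that for each $s\in S_\tau$ and each $j<i$, the image of $\{s\}\times\st v$ in $\A_j$ has diameter less than $1/i$ for every vertex $v$.

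Apply Lemma \ref{modify} with $m=m_\tau$ and $r=r_i$ to get $\pi:K_\tau\to\hat K_\tau$. This defines $\A_i$ and a map $\A_i\to\A_{i-1}$. Let $\W_{i,\tau}=\mathcal S_{K_\tau}$. For $j<i$, let $\W_{j,\tau}$ be the pullback under $\pi$ of the product of the covers $\W_{j,\tau'}$ and the one-member cover of the cube.

Let $G$ act on $\A_i^G$ by $(gx)(h)=x(hg)$. Let $X_i$ be the set of $x\in\A_i^G$ such that $x(g)=(s,z)\in S_\tau\times K_\tau$ implies $x(s_1s^{-1}g)=(s_1,z)$ for all $s_1\in S_\tau$. It is closed and invariant. A point of $X_i$ is a partition of $G$ into tiles $S_\tau c$, each labelled by a point of $K_\tau$. The map $\A_i\to\A_{i-1}$ induces $X_i\to X_{i-1}$. Put $X=\varprojlim X_i$.

The points of $X_i$ whose partition and types are those of $\T_i$ form the set $Z_i=\prod_{T\in\T_i}K_T$. Here and below a tile stands for its type. The maps $Z_i\to Z_{i-1}$ are onto. So $Z=\varprojlim Z_i$ is a nonempty closed subset of $X$, and it projects onto every $Z_i$.

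\medskip\noindent\emph{Upper bounds.}
Consider the covers $\U$ of $X$ pulled back from some $\A_j$ by $x\mapsto x_j(e)$. Every cover of $X$ is refined by $\U_D$ for such a $\U$ and a finite $D\subset G$. Since $(\U_D)_F=\U_{DF}$, these covers $\U$ suffice to compute $\mdim(X)$ and $\mdim_W(X)$.

Fix such a $\U$, and let $i>j$ be so large that $1/i$ is a Lebesgue number for the cover of $\A_j$. For a finite $F\subset G$, split $X$ into finitely many clopen sets according to the positions and types of the level $i$ tiles $T$ that meet $F$. On each of these sets, $\U_F$ is refined by a pullback of $\prod_T\pi^{-1}\mathcal S_{\hat K_T}$. This product has $\D\le\sum_Tn_T\le a|F^+|$. If $p$ is zero or invertible in $\pi_0W$, then by Lemma \ref{modify}(a) it also has
$$\D_W\le\sum_Tm_T\le\frac2i\,|F^+|.$$
Hence $\mdim(X)\le a$. Letting $i\to\infty$ gives $\mdim_W(X)=0$.

\medskip\noindent\emph{Lower bound.}
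Fix $j\ge1$, and let $\U$ be pulled back from the star cover of $\A_j$. For $T\in\T_j$, Lemma \ref{chains} and (i) give $\D_{E_p}(\W_{j,T})=n_T\ge(a-2^{-j})|T|$. By (i), Lemma \ref{modify}(b) loses at most $2^{-i}|T|$ on a tile $T$ of level $i$. Since $\D_{E_p}$ is additive on products, induction on $l\ge j$ gives
\begin{equation}\label{eq:lower}
\D_{E_p}(\W_{j,T})\ge\Big(a-2^{-j}-\sum_{j<i\le l}2^{-i}\Big)|T|\ge(a-2^{1-j})|T|
\end{equation}
for every $T\in\T_l$.

Fix such a $T$, and let $T_i\in\T_i$ be the tile containing it, for $i>l$. The pullback of $\W_{j,T}$ to $K_{T_i}$ arises by repeatedly taking products with one-member covers and applying $\pi^{-1}$. By (ii) and the second part of Lemma \ref{modify}(b), none of these operations changes $\D_{E_p}$.

Every cover of $Z$ is refined by the pullback of a cover of a finite product of spaces $K_{T'}$, with $T'\in\T_i$ and $i$ large. We may include $K_{T_i}$ among the factors. The space $Z$ projects onto this product, and pulling a pair of covers back along a surjection does not change the module $B$. So the pullback of $\W_{j,T}$ to $Z$ still satisfies \eqref{eq:lower}. It is refined by the restriction of $\U_T$ to $Z$. By Lemma \ref{basic}(a),
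$$\D_{E_p}(\U_T)\ge(a-2^{1-j})|T|.$$
The shapes of these tiles form a F\o lner sequence as $l\to\infty$, so $\mdim_{E_p}(\U)\ge a-2^{1-j}$. Letting $j\to\infty$, we get $a\le\mdim_{E_p}(X)\le\mdim(X)\le a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
The three conditions are necessary by Theorem \ref{main}. Conversely, suppose that $\Phi$ satisfies them. Extend $\Phi$ by homogeneity to $\mathbb Q_{\ge0}^k$. It is monotone and subadditive there, hence Lipschitz, so it extends to $[0,\infty)^k$.

Let $\mathbf x_+$ denote the coordinatewise positive part of $\mathbf x\in\mathbb R^k$. The function $\mathbf x\mapsto\Phi(\mathbf x_+)$ is sublinear, so it is the supremum of the linear forms below it. Their coefficient vectors form a bounded subset of $[0,\infty)^k$. Choose a sequence $\mathbf a^{(p)}$, indexed by the primes, that is dense in this subset. Then $\Phi(\mathbf n)=\sup_p\langle\mathbf a^{(p)},\mathbf n\rangle$. Put
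$$X_i=\prod_pX(p,a_i^{(p)}).$$

Let $E$ be valued. At most one prime fails to be invertible in the local ring $\pi_0E$. By Theorems \ref{main}(1) and \ref{primary}, there is therefore a prime $p$ such that $\mdim_E(X_i)\le a_i^{(p)}$ for all $i$. For $E=E_p$ we have $\mdim_E(X_i)=a_i^{(p)}$ for all $i$. Theorem \ref{main} now gives
$$\mdim\Big(\prod_iX_i^{n_i}\Big)=\sup_p\langle\mathbf a^{(p)},\mathbf n\rangle=\Phi(\mathbf n).\qedhere$$
\end{proof}

\begin{remark}
We close by explaining why the general problem needs more than \eqref{eq:JQ} does. When the factors are equal, the map $x\mapsto(x,T^Nx)$ of \cite{JQ} compares $X\times X$ with a longer orbit segment of $X$. For different factors there is no such map, and one needs obstructions that survive in products. In Bockstein's theory, a class may be divisible by $p$ or killed by a power of $p$, and the exponents play no role. In dynamics these exponents can grow linearly in $|F|$, on the same scale as the dimension. The construction above keeps the total rate of divisibility small, although it makes the dimension over every field vanish in the mean. A valuation records such rates. We have not determined which functions $E\mapsto\mdim_E(X)$ occur; that would be the analogue of Dranishnikov's realization theorem for dimension types \cite{Dr}.
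\end{remark}

\end{document}
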